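# The weak Leopoldt conjecture and Bloch–Kato Selmer groups for abelian varieties with arbitrary reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak Leopoldt conjecture for every abelian variety $A$ over a number field, at every prime. More precisely, the Bloch–Kato Selmer groups of $h^1(A)$ and $h^1(A)(2)$ have the dimensions required by the $p$-adic Beilinson conjecture, whatever the reduction of $A$. The proof rests on a study of pairs of curves on an arithmetic surface which meet only in points of small norm.

*Key words*: Selmer groups, weak Leopoldt conjecture, $p$-adic Beilinson conjecture, semistable reduction.
*Mathematics Subject Classification*: 11R23, 11G40, 19F27, 11N36.

## Introduction

In this article we determine two Bloch–Kato Selmer groups of an arbitrary abelian variety over a number field, and deduce the weak Leopoldt conjecture for it.

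Ertl and Yamada [EY] constructed rigid syntomic cohomology in the semistable case with a view to Perrin-Riou's $p$-adic Beilinson conjecture [PR]. Their theory, that of Nekovář and Nizioł [NN], and regulator formulae such as those of [HKM] concern the local side of this conjecture. Its global side depends on two statements in Galois cohomology. First, a Selmer group must have the dimension predicted by Bloch and Kato [BK], so that the $p$-adic regulator is the determinant of a square matrix. Second, Perrin-Riou's construction of the module of $p$-adic $L$-functions requires the weak Leopoldt conjecture [PR, §1.3].

Let $A$ be an abelian variety over a number field $F$, let $p$ be any prime, and put $V=H^1(A_{\overline F},\mathbb Q_p)$. Let $S$ be a finite set of finite places containing those above $p$ and those of bad reduction.

**Theorem A.** *We have*
$$H^1_f(F,V)=0,\qquad \dim H^1_f(F,V(2))=[F:\mathbb Q]\dim A,$$
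*and the localization map $H^2(G_{F,S},V(2))\to\bigoplus_{v\in S}H^2(F_v,V(2))$ is an isomorphism.*

**Theorem B.** *The weak Leopoldt conjecture holds for $A$: for $F_\infty=F(\mu_{p^\infty})$ we have*
$$H^2(G_{F_\infty,S},A[p^\infty])=0.$$
*Moreover $H^2(G_{F,S},V(r))=0$ for all but finitely many $r\in\mathbb Z$.*

The last assertion is Jannsen's vanishing conjecture [Ja] for $H^1$, up to finitely many twists. Results of this kind were known for special abelian varieties, chiefly those with an Euler system. Examples are CM elliptic curves, through the work of Rubin [Ru], and modular abelian varieties over abelian fields, by Kato [K2]. We use neither automorphic forms nor Euler systems. The intermediate step is the following.

**Theorem C.** *Let $C$ be a smooth projective geometrically connected curve over $F$.*

1. *The kernel of the norm $SK_1(C)\to F^\times$ is torsion.*
2. *If $C$ has split semistable reduction with dual graph $\Gamma_v$ at each $v\in S$, then the boundary map $K_2(C)_{\mathbb Q}\to\bigoplus_{v\in S}H_1(\Gamma_v,\mathbb Q)$ is surjective.*

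Part 1 was conjectured by Bloch [Bl]. The connection between Bloch's conjecture and Jannsen's, through Kato's Hasse principle [K1], goes back to Raskind [Ra].

The idea of the proof is as follows. A real linear form on $SK_1(C)$ gives an additive arithmetic function on the residue field of each closed point, and any two horizontal curves give one linear relation between these functions. If the two curves have very different heights, they often meet only in points of small norm. There are then far more relations than unknowns, and a variance argument shows that only the obvious solutions remain.

Collecting relations with small prime factors is the idea of index calculus [HM]. The variance argument is in the spirit of Garland [Gar] and of Elliott's work on additive functions [El]. The mean value estimate in §1.1 follows Gallagher [Gal] and Weiss [We].

We do not prove that $K_2$ spans the Selmer group, that the $p$-adic regulator is non-zero, or any formula for $L$-values.

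### Overview of the paper

In Section 1 we count algebraic numbers with small prime factors. In Section 2 we use this count to construct a probability space of pairs of curves with good independence properties. Section 3 contains the variance argument. In Section 4 we deduce Theorems C, A and B, in this order.

### Notation and conventions

We write $\partial_z$ for the tame symbol at $z$. The groups $K_2(C)$ and $SK_1(C)$ are the kernel and cokernel of $K_2(F(C))\to\bigoplus_zk(z)^\times$. The group $G_{F,S}$ is the Galois group of the maximal extension unramified outside $S$ and infinity.

In Sections 1–3 the letter $p$ is a variable prime, and $o(1)$ refers to a parameter $y\to\infty$, all other parameters being fixed. The *size* of a prime $P$ of norm in $[y,y^2]$ is $\ell(P)=\log NP/\log y$. A measure on such primes is *regular* if its image under $\ell$ tends weakly to Lebesgue measure on $[1,2]$.

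Let $\pi_k$ be the density of a sum of $k$ independent uniform variables on $[1,2]$. For a large integer $u$ put
$$w(\ell_1,\ell_2)=\pi_{u-2}(\tfrac{3u}2-\ell_1-\ell_2)/\pi_u(\tfrac{3u}2).$$
This is the joint density of two out of $u$ such variables, conditioned on the total being $3u/2$. By the local central limit theorem, $1/2\le w\le2$. Finally $\varepsilon=u^{-N_0}$, where $N_0$ is a large absolute constant.

## 1. Principal ideals with small prime factors

The primes considered here may be much smaller than the discriminant, so zero-free regions are of no use. We use a mean value estimate instead.

### 1.1. A mean value estimate

Fix $n$ and $B$. Constants in this section depend only on them. Let $\mathcal K$ be a totally complex field of degree $n$ with $|\mathrm{disc}\,\mathcal K|\le y^B$.

After choosing uniformizers, we view each unitary Hecke character as a completely multiplicative function of modulus one on ideals. We write it as $\omega=\psi N^{i\tau}$, with $\psi$ trivial on the diagonal $\mathbb R_{>0}$. Let $\mathfrak X$ be the set of $\psi$ whose conductor norm and archimedean parameters are at most $y^B$. It has $y^{O(1)}$ elements.

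Let $\mu$ be a regular probability measure on primes of $\mathcal K$ with $\mu(P)\le3/NP$, and put $\hat\mu(\omega)=\int\omega\,d\mu$.

**Lemma 1.1.** *There is an integer $k=O(1)$ such that*
$$\sum_{\psi\in\mathfrak X}\int_{|\tau|\le y^B}|\hat\mu(\psi N^{i\tau})|^{2k}\,d\tau\ll\frac1{\log y}.$$

*Proof.* Let $\kappa$ be the residue of $\zeta_{\mathcal K}$. Let $h$ be smooth with compact support in $[c,\infty)$, let $\psi$ be a quotient of two members of $\mathfrak X$, and let $|\tau|\le2y^B$. Mellin inversion and the convexity bound on the line $1/2$ give
$$\sum_{\mathfrak a:\ \mathfrak d\mid\mathfrak a}\frac{\psi(\mathfrak a)}{N\mathfrak a^{1-i\tau}}\,h\Big(\frac{\log N\mathfrak a}{\log y}\Big)=1_{\psi=1}\frac{\kappa\log y}{N\mathfrak d}\,\hat h(\tau\log y)+O_h\big(y^{O(1)-c/2}\big).\tag{1.1}$$
In particular $\sum_{N\mathfrak a\le z}N\mathfrak a^{-1}\gg\kappa\log y$ for a suitable $z=y^{O(1)}$.

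Let $\lambda_{\mathfrak d}$, for $N\mathfrak d\le z$, be Selberg's weights for sifting the primes of norm less than $y$. Then $|\lambda_{\mathfrak d}|\le1$ and $\sum\lambda_{\mathfrak d}\lambda_{\mathfrak e}/N[\mathfrak d,\mathfrak e]=1/G$, where
$$G\ge\prod_{y\le NP\le z}(1-NP^{-1})\sum_{N\mathfrak a\le z}N\mathfrak a^{-1}\gg\kappa\log y.$$
Take $h\ge0$ equal to $1$ on $[k,2k]$ and supported in $[k-1,2k+1]$. Put
$$\nu(\mathfrak a)=\Big(\sum_{\mathfrak d\mid\mathfrak a}\lambda_{\mathfrak d}\Big)^2N\mathfrak a^{-1}h\Big(\frac{\log N\mathfrak a}{\log y}\Big).$$
For large $k$, (1.1) and Schur's test bound the Gram operator of our characters in $L^2(\nu)$ by $O(\kappa/G+y^{-1})=O(1/\log y)$. The multiplicative convolution $\mu^{*k}$ is a probability measure bounded by $k!\,3^k\nu$. The lemma follows by duality. ∎

Put $\|\omega\|=(1-|\hat\mu(\omega)|^2)^{1/2}$. Up to a factor $\sqrt2$, this is the $L^2(\mu\otimes\mu)$-norm of $\omega(P)-\omega(P')$. Hence $\|\omega\omega'\|\le\|\omega\|+\|\omega'\|$.

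**Lemma 1.2.** *There are constants $K$ and $c>0$ with the following properties, where $e=K!$.*

1. *The set $\mathfrak F=\{\psi\in\mathfrak X:\psi^e=1,\ \|\psi\|\le1/2\}$ has at most $K$ elements.*
2. *Suppose that $\omega=\psi N^{i\tau}$ has conductor norm and archimedean parameters $O(y^{B/2})$, and that $\|\omega\|\le c$. Then $\psi\in\mathfrak F$ and $\|\psi\|+|\tau|\log y\ll\|\omega\|$.*

*Proof.* The function $|\hat\mu|$ changes by at most $1/4$ when $\tau$ moves by $1/(8\log y)$. Consider a family of characters in our range with $|\hat\mu|\ge1/2$, in which members with the same $\psi$ have their $\tau$ more than $1/\log y$ apart. Lemma 1.1 bounds its size by a constant $K$. This gives (1).

Applying the same bound to $1,\omega,\dots,\omega^K$, we find $1\le r\le K$ with $\psi^r=1$ and $|r\tau|\le1/\log y$. By regularity, $|r\tau|\log y\asymp\|N^{ir\tau}\|\le K\|\omega\|$. Now (2) follows from the triangle inequality. ∎

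### 1.2. Equidistribution

We call $\mu$ *$u$-good* if no $\psi\in\mathfrak F$ satisfies $\varepsilon^4<\|\psi\|\le u^{-1/5}$. Let $\mathfrak E$ be the set of $\psi\in\mathfrak F$ with $\|\psi\|\le\varepsilon^4$. Each $\psi\in\mathfrak E$ equals a fixed $e$-th root of unity $\zeta_\psi$ outside a set of $\mu$-measure $O(\varepsilon^8)$.

Let $\mathcal O\subset\mathcal K$ be an order which is regular on the support of $\mu$, and let $\mathfrak m\subset\mathcal O$ be an invertible ideal. Assume $|\mathrm{disc}\,\mathcal O|\le y^{B/4}$ and $N\mathfrak m\le y^{B/4}$. Put $U_{\mathfrak m}=\ker(\hat{\mathcal O}^\times\to(\mathcal O/\mathfrak m)^\times)$.

Let $M$ be an invertible fractional ideal, and let $\xi_0\in M$ generate $M/\mathfrak mM$. Let $\mathbf m$ be a finite idele which generates $M$ and is congruent to $\xi_0$ modulo $\mathfrak mM$. Assume
$$\vartheta:=\log N(\xi_0M^{-1})/\log y=3u/2+O(1).$$
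Let $h(\xi)=h_0((\xi-\xi_0)/Y)$ for a fixed smooth bump function $h_0\ge0$ on $\mathcal K\otimes\mathbb R$. Assume that all conjugates of $\xi_0/Y$ have modulus in $[y,y^{B/4}]$, and that $\mathfrak mM$ has covering radius $o(Y)$.

**Proposition 1.3.** *Suppose that $u$ is large and $\mu$ is $u$-good. The $h$-weighted mean over $\xi\in\xi_0+\mathfrak mM$ of*
$$\sum_{\xi\mathcal O=MP_3\cdots P_u}\ \prod_{r=3}^uNP_r\,\mu(P_r)$$
*equals*
$$\kappa_{\mathcal O}\,\frac{N\mathfrak m}{\#(\mathcal O/\mathfrak m)^\times}\,\pi_{u-2}(\vartheta)\Big(\sum_{\psi\in\mathfrak E,\ \psi(U_{\mathfrak m})=1}\zeta_\psi^{u-2}\psi(\mathbf m)+O(\varepsilon^3)\Big),$$
*where $\kappa_{\mathcal O}\ge y^{-o(1)}$ depends only on $\mathcal O$ and $y$.*

*Proof.* Primes dividing $\mathfrak m$ do not occur in the sum, and they have $\mu$-measure $O(1/y)$. The conditions on $\xi$ say that $\mathbf m\,P_3\cdots P_u\,\xi_\infty$ is trivial in $\mathbb A_{\mathcal K}^\times/\mathcal K^\times U_{\mathfrak m}$. We periodize $h$ on this group and apply Fourier inversion.

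On the support of $h$ we have $N\xi\sim N\xi_0$, and the lattice sum of $h$ is asymptotic to its integral divided by the covolume. So, up to a factor $1+o(1)$, the mean is
$$\kappa_{\mathcal O}\frac{N\mathfrak m}{\#(\mathcal O/\mathfrak m)^\times}\cdot\frac{\log y}{2\pi}\sum_{\psi(U_{\mathfrak m})=1}\int\hat\mu(\omega)^{u-2}\,\omega(\mathbf m)\,\frac{\hat h(\omega)}{\hat h(1)}\,d\tau.$$
Here $\hat h$ is the multiplicative Fourier transform. The number $(\kappa_{\mathcal O}\log y)^{-1}$ is, up to a bounded factor, the class number times the regulator of $\mathcal O$ divided by $|\mathrm{disc}\,\mathcal O|^{1/2}$. This is at most $y^{o(1)}$.

Archimedean parameters above $y^{B/2}$ are negligible, by the decay of $\hat h$. Call a remaining $\omega$ *major* if $\psi\in\mathfrak E$ and $|\tau|\le1/\log y$. Every other $\omega$ has $\|\omega\|\ge u^{-1/4}$, by Lemma 1.2 and $u$-goodness. By Lemma 1.1 these contribute $O(\exp(-\sqrt u/4))$.

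For major $\omega$ we have
$$\hat\mu(\omega)=\zeta_\psi\int_1^2y^{i\tau\ell}d\ell+O(\varepsilon^8),\qquad\omega(\mathbf m)\frac{\hat h(\omega)}{\hat h(1)}=\psi(\mathbf m)y^{-i\tau\vartheta}+o(1).$$
Fourier inversion for $\pi_{u-2}$ concludes the proof, since $\pi_{u-2}(\vartheta)\asymp u^{-1/2}$. ∎

## 2. Pairs of curves on an arithmetic surface

Let $L$ be a totally complex number field, let $C/L$ be a smooth projective geometrically connected curve, and let $x_0\ne x_1$ be points of $C(L)$. Choose a function $t$ of degree at least $2$ whose only pole is $x_0$ and with $t(x_1)=0$. Let $t\colon\mathcal C\to\mathbb P^1_{\mathcal O_L}$ be the normalization. It is finite and flat.

For coprime integers $a,b$ we identify the function $g=bt-a$ with the fibre $\operatorname{Spec}\mathcal O_g$ over $(a:b)$. The ring $\mathcal O_g$ has rank $n=[L:\mathbb Q]\deg t$, and its discriminant is a form in $a,b$. We shall take $|a|,b\asymp H:=y^{100}$. Fix $B$ large in terms of $t$. This fixes $K$ and $e$.

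Put $D=e(\overline{x}_1+m\,t^*\infty)$, $\mathcal M=\mathcal O(D)$ and $\Lambda=H^0(\mathcal C,\mathcal M)$. We take $m$ so large that $H^1(\mathcal C,\mathcal M(-2))=0$ and that $\Lambda$ separates subschemes of length at most $3$ in every smooth fibre. Elements of $\Lambda$ are rational functions. By their zeros we mean their zeros as sections of $\mathcal M$.

### 2.1. Archimedean position

Let $\sigma$ run through the complex places of $L$. Zeros are taken in $\coprod_\sigma C_\sigma(\mathbb C)$. An element $f\in\Lambda\otimes\mathbb R$ is *generic* if its zeros $z'$ are simple and different from $x_0,x_1$, and the numbers $t(z')$, $\overline{t(z')}$ are pairwise distinct. Let $d$ be the number of these zeros.

Choose a set $J$ of more than $4d+1$ non-zero real numbers $\theta_j$ which are not branch values of $t$. Put $g_j=t-\theta_j$.

The *logarithms of $f$* are the functions $1$ and $g\mapsto\log|g(z')|$, where $z'$ is a zero of $f$. The *logarithms of $g$* are the functions $1$ and $f\mapsto\log|f(z)|$, where $z$ is a zero of $g$. Weil reciprocity on $C_\sigma$ gives
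$$\lambda_\sigma(f,g):=\sum_{z'\mid\sigma}\log|g(z')|+a_\sigma(f)=\sum_{z\mid\sigma}\log|f(z)|+b_\sigma(g),$$
where the smooth functions $a_\sigma,b_\sigma$ come from the poles.

**Lemma 2.1.** *There is a finite family $(f_i)_{i\in I}$ of generic elements such that:*

1. *the logarithms of each $f_i$ are linearly independent on $\{g_j\}$, and those of each $g_j$ are linearly independent on $\{f_i\}$;*
2. *if a function on $I\times J$ is a combination of the logarithms of $f_i$ for each $i$, and of those of $g_j$ for each $j$, then it is a combination of $1$ and the $\lambda_\sigma$.*

*Proof.* For generic $f$ consider the functions
$$1,\qquad\log|t(z')-\theta|,\qquad(t(z')-\theta)^{-1},\qquad(\overline{t(z')}-\theta)^{-1}$$
of a real variable $\theta$. The derivative of a combination is rational, with a denominator of degree $4d$. By Rolle's theorem these functions are independent on $J$. Likewise, for two generic $f$ in general position, the spans of their logarithms in $\mathbb R^J$ meet only in the constants. The logarithms of $g_j$ are independent on generic $f$, being singular along distinct hyperplanes.

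By finite-dimensionality it remains to prove (2) with $f$ ranging over all generic elements. So suppose that
$$v_j+\sum_{g_j(z)=0}c_z\log|f(z)|=c'_0(f)+\sum_{z'}c'_{z'}(f)\log|t(z')-\theta_j|\qquad(j\in J).$$
Locally the real coefficients $c'$ are real analytic in $f$. Apply $\partial\bar\partial$ along a general complex line. The left side vanishes. By the independence above, the coefficient of $(t(z')-\theta_j)^{-1}$ gives $\bar\partial c'_{z'}\cdot\partial t(z')=0$. Hence $c'_{z'}$ is locally constant.

Now subtract the equations for two indices $j$ and apply $\partial$. We obtain a linear relation with constant coefficients between the algebraic forms $d\log f(z)$ and $d\log(t(z')-\theta_j)$.

The variety of pairs $(f,z')$ over a given $\sigma$ is a vector bundle over $C_\sigma$. So we may continue the relation to a general point of the divisor $z'=z$, for any $z$ over $\sigma$. Residues give $c_z=c'_{z'}$. Thus $c_z$ depends only on $\sigma$. After subtracting a combination of the $\lambda_\sigma$, the vector $(v_j)$ lies in the span of the logarithms of every generic $f$. It is therefore constant. ∎

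### 2.2. The intersection measure

Let $W_0=\prod_{p\le R}p$ and $W=W_0^{r_0}$. Here $R$ exceeds all primes where $\mathcal C$ is not smooth or $t$ is inseparable. Define $X$ by $X^nH^{e([L:\mathbb Q]+mn)}=y^{3u/2}$. For small $\delta>0$ put
$$\mathcal F_i=\{f\in1+W\Lambda:\ \|f/X-f_i\|\le\delta\},$$
$$\mathcal G_j^0=\{bt-a:\ \gcd(a,b)=1,\ a\equiv b\equiv1\bmod W_0,\ \|(a,b)/H-(\theta_j,1)\|\le\delta\}.$$
A curve $g\in\mathcal G_j^0$ avoids $D$ above the primes $p\le R$. So $M_g=\mathcal M|_g$ is the $e$-th power of an invertible fractional ideal which is trivial at those primes. The choice of $X$ gives
$$\log N(f|_g\,M_g^{-1})=\tfrac{3u}2\log y+O(1).\tag{2.1}$$

Let $\mathcal P$ be the set of points $P\in\mathcal C$ with residue field $\mathbb F_p$, $y\le p\le y^2$, at which $t$ is étale. Put
$$\mu(P)=\ell(P)/p^2,\qquad\iota(c,P)=p\cdot1_{P\in c},\qquad\mu_c=\iota(c,\cdot)\,\mu,$$
where $c$ is one of the curves $f,g$. The Weil bound and the prime ideal theorem show that $\mu$ is regular.

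Count lattice points in $\mathcal F_i$ or $\mathcal G_j^0$. The probability of passing through up to three given points above distinct primes is $(1+o(1))\prod p^{-1}$. Two distinct points above the same $p$ lie on $f$ with probability $O(p^{-2})$. For a given point, at most $n$ others above $p$ can lie with it on a curve $g$. Expanding the square therefore gives the Turán estimate
$$\mathbb E_c\ \iota(c,P_1)\Big|\int(\iota(c,P_2)-1)\,\phi(P_2)\,d\mu(P_2)\Big|^2=o(1).\tag{2.2}$$
It is uniform in $P_1$ and in $|\phi|\le1$ supported on $p_2\ne p_1$, and it also holds without the factor $\iota(c,P_1)$. In particular $\mu_c$ is regular outside a proportion $o(1)$ of the curves. By Hilbert's irreducibility theorem, $\mathcal O_g$ is a domain outside a proportion $o(1)$. Section 1 thus attaches sets $\mathfrak F_g\supset\mathfrak E_g$ to almost every $g$.

**Choice of parameters.** Take $8K|J|$ large candidates for $u$, all divisible by $e$, for which the intervals $(\varepsilon^4,u^{-1/5}]$ are disjoint. Take $R$ and $1/\delta$ large in terms of all of them. Then take $8K|J|$ large candidates for $r_0$, for which the intervals $(r_0,2r_0]$ are disjoint.

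For $\psi\in\mathfrak F_g$ let $r(\psi)$ be the least $r$ such that $\psi$ is trivial on the components of $U_{W_0^r}$ above the primes $p\le R$. Let $\mathcal G_j\subset\mathcal G_j^0$ consist of those $g$ for which:

- $\mathcal O_g$ is a domain;
- $\mu_g$ is regular and $u$-good;
- no $r(\psi)$ lies in $(r_0,2r_0]$.

Since $\#\mathfrak F_g\le K$, there is a choice of $u$ and $r_0$ with $\#\mathcal G_j\ge\frac12\#\mathcal G_j^0$ for every $j$. We let $y\to\infty$ along a sequence on which this choice is constant. The estimate (2.2) remains true on $\mathcal G_j$.

Let $e_g\ge1$ be the number of $\psi\in\mathfrak E_g$ which are trivial on $U_W$. Put
$$\kappa_g^{-1}=\kappa_{\mathcal O_g}\,\frac{W^n}{\#(\mathcal O_g/W)^\times}\,e_g\,\pi_u(\tfrac{3u}2).$$

**Definition 2.2.** A *configuration* is a tuple $(i,j,f,g,P_1,\dots,P_u)$ with $f\in\mathcal F_i$, $g\in\mathcal G_j$ and $P_r\in\mathcal P$ above distinct primes, such that $f|_g\,\mathcal O_g=M_gP_1\cdots P_u$. Its mass is
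$$\frac{\kappa_g\prod_r\ell(P_r)}{\#\mathcal F_i\,\#\mathcal G_j}.$$
We write $\mathbf E$ for the expectation with respect to the normalized mass. It is symmetric in the $P_r$.

### 2.3. Independence

For a function $\alpha(f,j,P)$, let $\alpha^\flat(i,j,P)$ be its mean over the $f\in\mathcal F_i$ through $P$. Define $\beta^\flat(i,j,P)$ for $\beta(g,i,P)$ in the same way, using all of $\mathcal G_j$ if no member passes through $P$. Let $\mathbf E^\flat$ be the mean in which $i,j$ are uniform and $(P_1,P_2)$ has measure $w\cdot\mu\otimes\mu$.

**Proposition 2.3.** *The following hold, with constants independent of $u$.*

1. *Up to $O(\varepsilon)$ in total variation, $(i,f,j,P_1,P_2)$ is distributed as follows: $i$, $j$ and $f\in\mathcal F_i$ are uniform, and $(P_1,P_2)$ has measure $w\cdot\mu_f\otimes\mu_f$. The same holds with $g$ in place of $f$.*
2. *For $|\alpha|,|\beta|\le1$ and $r,s\in\{1,2\}$,*
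$$\mathbf E\,\alpha(f,j,P_r)\beta(g,i,P_s)=\mathbf E^\flat\alpha^\flat(i,j,P_r)\beta^\flat(i,j,P_s)+O(\varepsilon).$$
*If $\alpha$ or $\beta$ does not depend on $P$, its $\flat$ may be replaced by the mean over all of $\mathcal F_i$ or $\mathcal G_j$.*

*Proof.* A pair $(f,g)$ carries total weight $\kappa_g\sum\prod\ell(P_r)\le y^{o(1)}$. The probability that $f\cap g$ has length at least two above some $p\in[y,y^2]$, at points of $\mathcal P$, is $O(1/y)$. So we may drop the requirement of distinct primes, except for $p_1\ne p_2$.

Fix $i,j$. For $f,g$ through $P_1,P_2$ put
$$\Omega_g(f)=\frac{\kappa_g}{w(\ell(P_1),\ell(P_2))}\sum_{P_3,\dots,P_u}\ \prod_{r\ge3}\ell(P_r),$$
summed over the factorizations in Definition 2.2. We claim that
$$\big|\mathbb E_{f\ni P_1,P_2}(\Omega_g(f)-1)(\Omega_{g'}(f)-1)\big|=O(\varepsilon^3)\tag{2.3}$$
on average over $(P_1,P_2,g,g')$. The average is for $\mu\otimes\mu$ and uniform $g,g'$, with weight $\prod_{r=1,2}\iota(g,P_r)\iota(g',P_r)$.

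The case $g=g'$ is negligible. Otherwise put $q=ab'-a'b$, a non-zero multiple of $p_1p_2$. Replace $f$ by $f+Wg's+Wgs'$, with $s,s'\in H^0(\mathcal C,\mathcal M(-1))$. The first added term vanishes on $g'$. Since $H^1(\mathcal M(-2))=0$, its restriction to $g$ can be any element of $qWM_g$. The second term plays the symmetric role.

If the prescribed restriction is $O(X/H^3)$, we can make the added term $O(X/H)$. Indeed, restriction to $g$ is uniformly surjective over $\mathbb R$, and its integral kernel has covering radius $O(H)$. Shifts of this size change our means by $o(1)$.

Averaging independently over the two shifts, we may replace both $\Omega_g$ and $\Omega_{g'}$ by the local means of Proposition 1.3. For $g$ we take $Y=X/H^3$, $M=P_1P_2M_g$ and $\mathfrak m=qW(P_1P_2)^{-1}$.

The character sum in that proposition is always $O(K)$. We show that it equals $e_g$ outside a set of $(P_1,P_2,g,g')$ of measure $O(\varepsilon^8)$.

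First suppose that $\psi\in\mathfrak E_g$ is trivial on $U_{\mathfrak m}$ but not on $U_W$. If $\psi$ is non-trivial on the units above some $p>R$, fix such a $p$ for $(g,\psi)$; then $p\mid q$. Otherwise $r(\psi)>2r_0$, and $p^{r_0}\mid q$ for some $p\le R$. These events have measure $O(1/R+R\,2^{-r_0})+o(1)$.

Next suppose that $\psi$ is trivial on $U_W$. We have $f\equiv1\bmod W$, and $M_g$ is an $e$-th power. So $\psi(\mathbf m)=\psi(P_1)\psi(P_2)$. Outside measure $O(\varepsilon^8)$ the term of $\psi$ is therefore $\zeta_\psi^u=1$.

Put $\mathfrak S=\prod_{p\mid q,\,p>R}(1-1/p)^{-n}$. When the character sum is $e_g$ and $f|_g$ generates $M/\mathfrak mM$, the local mean lies between $1-O(\varepsilon^3)$ and $\mathfrak S(1+O(\varepsilon^3))$. The element $f|_g$ fails to generate with probability $O(\mathfrak S-1)+o(1)$. In that case the local mean is zero, unless the failure occurs at a point of $\mathcal P$, which has probability $O(1/y)$.

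Every fixed moment of $\mathfrak S$ is $1+O(1/R)+o(1)$. To see this, count the $g'$ for which $q$ is divisible by a given small integer; the large prime factors of $q$ change $\mathfrak S$ by $1+o(1)$. This proves (2.3).

Now let $\alpha$ depend on $(f,j,P_1,P_2)$ and $\beta$ on $(g,i,P_1,P_2)$, both bounded by $1$. Cauchy–Schwarz in $(f,P_1,P_2)$ and (2.3) allow us to replace $\Omega$ by $1$. Thus
$$\mathbf E\,\alpha\beta=\mathbb E_{i,j,f,g}\iint_{p_1\ne p_2}\alpha\beta\,w\prod_{r=1,2}\iota(f,P_r)\iota(g,P_r)\,d\mu\,d\mu+O(\varepsilon).$$
By (2.2) and Cauchy–Schwarz, we may delete $\iota(f,P_r)$ when $\alpha$ does not depend on $P_r$. The same holds for $\iota(g,P_r)$ and $\beta$. Moreover the mean of $\iota(c,P)$ over $c$ tends to $1$ in $L^1(\mu)$. Both assertions follow. ∎

## 3. Rigidity of symbols

Let $C/F$ have split semistable reduction at a finite set $S$ of places, possibly empty. We regard $\Gamma_v$ as the skeleton of the Berkovich curve.

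A *symbol* is a map $\chi\colon C(\overline F)\times\overline F^\times\to\mathbb R$, additive in the second variable, with the following property. We have
$$\sum_z\chi(z,\partial_z\{f,g\})=0\tag{3.1}$$
whenever, at each place of $\overline F$ above $S$, one of $|f|,|g|$ is constant on the skeleton. We extend $\chi$ additively to divisors.

**Theorem 3.1.** *For every symbol, $\chi(z,\alpha)$ is independent of $z$.*

We first treat units $\alpha$. Fix $x_0\ne x_1$ and a totally complex field $L\supset F$ of definition, and apply Section 2.

In §§3.1–3.2, the sign $\ll$ allows a factor $O(u^{c})$ with $c$ absolute. We take $N_0$ larger than all the exponents which occur. So a quantity $\ll\varepsilon$ is as small as we wish.

### 3.1. Additive functions on one curve

For large $R$ and $r_0$, every $f\in1+W\Lambda$ has $|f|=1$ on the skeleta. So (3.1) holds for every configuration. We claim that it takes the form
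$$Z:=\sum_{r=1}^u\alpha(f,P_r)+\Phi_f(g)=\sum_{r=1}^u\beta(g,P_r)+\Psi_g(f).\tag{3.2}$$
Here $\Phi_f$ is a combination of the logarithms of $f$, evaluated at $g/H$, and $\Psi_g$ is a combination of the logarithms of $g$, evaluated at $f/X$.

Indeed, any homomorphism from the multiplicative group of a number field to $\mathbb R$ is a formal combination of the $\log|\cdot|_v$. We apply this to the residue fields of the zeros of $f$ and of $g$.

The two curves meet only at the $P_r$, each time with length one. Neither is vertical there, because $\deg t\ge2$ and the primes $p_r$ are distinct. So each $P_r$ gives exactly one place on each curve, with valuation one. The other finite valuations come from $D$ and $t^*\infty$, and they depend only on the curve on which they are taken. Finally, the terms of (3.1) at $x_0,x_1$ are a function of $f$ plus a function of $g$. This proves (3.2).

By the product formula, $\sum_r\ell(P_r)$ is a combination of $1$ and $\sum_{z'}\log|g(z')|$ when $f$ is fixed. We may therefore subtract an affine function of $\ell(P)$ from $\alpha(f,\cdot)$ and compensate exactly in $\Phi_f$. We call this a *renormalization* of $f$. The same applies to $g$. By (2.1), $\sum_r\ell(P_r)=3u/2+o(1)$.

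Put $\rho(v)=\min(1,v^2)$, and let $[v]$ be the point of $[-1,1]$ nearest to $v$. For at most $2u+2$ real numbers we have
$$\Big(\sum[v_k]\Big)^2\ll\rho\Big(\sum v_k\Big)+\sum_{k\ne l}\rho(v_k)\rho(v_l).\tag{3.3}$$
This is clear if all $|v_k|\le1$. If some $|v_k|>1$, then either $|\sum v_l|\ge1/2$ or another term has modulus at least $1/(4u+4)$.

**Lemma 3.2.** *Let $\nu$ be a probability measure on a space with a uniformly distributed function $\ell$ to $[1,2]$. Let $P_1,\dots,P_u$ be independent with law $\nu$, conditioned on $\sum\ell(P_r)=3u/2$. For $\phi\in L^2(\nu)$, the squared distance from $\phi$ to the affine functions of $\ell$ is $O(\operatorname{Var}\sum\phi(P_r))$, with an absolute constant.*

*Proof.* Resample $(P_1,P_2)$ given the other points. The variance is at least
$$\tfrac12\,\mathbb E\big(\phi(P_1)+\phi(P_2)-\phi(P_1')-\phi(P_2')\big)^2.$$
Write $\phi=\phi_0(\ell)+\phi_1$, where $\phi_1$ has mean zero given $\ell$. The four points are independent given their sizes, and $w\ge1/2$. So the expression is at least an absolute constant times
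$$\|\phi_1\|^2+\int\big(\phi_0(\ell_1)+\phi_0(\ell_2)-\phi_0(\ell_3)-\phi_0(\ell_1+\ell_2-\ell_3)\big)^2,$$
where all four arguments lie in $[1,2]$.

The integral is the quadratic form of multiplication by a function bounded below by a positive constant, plus a Hilbert–Schmidt operator. By Cauchy's functional equation, its kernel consists of the affine functions. It is therefore coercive on their orthogonal complement. ∎

The variance in Lemma 3.2 depends only on the pair measure $w\cdot\nu\otimes\nu$. For bounded $\phi$ the lemma applies, with error $o(1)$, to regular measures: one couples $\ell$ with an exactly uniform variable.

Let $|\Phi_f|$ be the maximum modulus of the coefficients of $\Phi_f$. Put
$$a_f=\mathbf E[\rho(\alpha(f,P_1))\mid f]+\rho(|\Phi_f|),$$
and define $b_g$ in the same way from $\beta$ and $\Psi_g$. Let $\varepsilon_f$ be $\varepsilon$ plus the error in Proposition 2.3(1) conditional on $f$, with $\varepsilon_f=1$ if $\mu_f$ is not regular. Then $\mathbf E\varepsilon_f\ll\varepsilon$.

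**Lemma 3.3.** *Each $f$ has a renormalization with $a_f\ll\mathbf E[\rho(Z)\mid f]+\varepsilon_f$. The same holds for $g$.*

*Proof.* Call the right side $\gamma$. We may assume that it is small. Let $a(s)$ be the infimum of $a_f$ over all renormalizations, for the symbol $\chi/s$. We claim that
$$a(s)\ll a(s)^2+\gamma\qquad(s\ge1).$$
The function $a(s)$ is continuous, since $a(s)\le a(s')\le(s/s')^2a(s)$ for $s'\le s$. It tends to $0$ at infinity. So the claim implies the lemma.

To prove the claim, rescale to $s=1$ and assume that $a=a(1)$ is small. Choose a renormalization which is optimal up to $\varepsilon$, and put $\gamma'=a^2+\gamma$. By (3.3), Proposition 2.3(1) and $w\le2$,
$$\mathbf E\Big[\Big(\Phi_f+\sum[\alpha(f,P_r)]\Big)^2\ \Big|\ f\Big]\ll\gamma'.$$
Up to $O(\delta)$, the function $\Phi_f$ depends only on $j$. In the law of Proposition 2.3(1), the index $j$ is independent of $(P_1,P_2)$.

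Lemma 3.2 therefore gives an affine function $\phi$ of $\ell$ with $\|[\alpha]-\phi\|^2\ll\gamma'$. It also follows that $(\Phi_f+\sum\phi(P_r))^2\ll\gamma'$ for every $j$. By Lemma 2.1(1), the coefficients of $\Phi_f+\sum\phi(P_r)$ are $\ll\sqrt{\gamma'}$.

Since $a$ and $\gamma$ are small, $|\phi|\le1/2$. Hence $\rho(\alpha-\phi)\le4([\alpha]-\phi)^2$. Renormalizing by $\phi$ gives $a\ll\gamma'$. ∎

### 3.2. Comparison of the two curves

Call a function on configurations *trivial* if it has the form
$$T=\sum_r\phi(P_r)+\sum_\sigma c_\sigma\lambda_\sigma(f/X,g/H),$$
with $\phi\colon\mathcal P\to\mathbb R$ arbitrary. Subtracting a trivial function preserves the form of (3.2). Put
$$\Delta(s)=\inf_T\mathbf E\,\rho((Z-T)/s).$$

**Proposition 3.4.** *We have $\Delta(s)\ll\varepsilon$ for all $s>0$.*

*Proof.* As in Lemma 3.3, it suffices to prove $\Delta(s)\ll\Delta(s)^2+\varepsilon$. Rescale to $s=1$ and subtract a trivial function, so that $\mathbf E\rho(Z)\le\Delta:=\Delta(1)+\varepsilon$. We may assume that $\Delta$ is small. Put $\gamma=\Delta^2+\varepsilon$.

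*Step 1: few curves are exceptional.* Renormalize as in Lemma 3.3. Then $\mathbf Ea_f,\mathbf Eb_g\ll\Delta$.

For $0\le\beta'(g,i,P)\le1$, apply Proposition 2.3(2) to $\beta'$ and the function $\mathbf E[\beta'\mid f]$. This gives
$$\mathbf E\big(\mathbf E[\beta'\mid f]\big)^2\ll(\mathbf E\beta')^2+\varepsilon.\tag{3.4}$$
Now $\rho(Z)\ll\sum\rho(\beta(g,P_r))+\rho(|\Psi_g|)$. So (3.4) and Lemma 3.3 give $\mathbf Ea_f^2\ll\gamma$. Symmetrically, $\mathbf Eb_g^2\ll\gamma$.

*Step 2: few points are exceptional.* Let $\phi(P)$ be a median of $\beta(g,P)$, for $j$ uniform and $g\in\mathcal G_j$ uniform through $P$. Put
$$c(P)=\mathbb E_i\,\rho(\alpha-\phi)^\flat(i,P)+\mathbb E_j\,\rho(\beta-\phi)^\flat(j,P).$$
Equation (3.2) expresses $Q=\alpha(f,P_1)-\beta(g,P_1)$ through terms which do not involve $P_1$. For $0\le h\le1$ on $\mathcal P$, Proposition 2.3(2) therefore gives
$$\mathbf E\,h(P_1)\rho(Q)\ll\Delta\int h\,d\mu+\varepsilon.$$
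For $v>0$, the events $\alpha>\phi+v$ and $\beta\le\phi$ together imply $Q>v$, and similarly with the signs reversed. Apply Proposition 2.3(2) to their indicator functions and integrate over $0<v<1$. Using also $\rho(\beta-\phi)\le2\rho(Q)+2\rho(\alpha-\phi)$, we obtain
$$\int hc\,d\mu\ll\Delta\int h\,d\mu+\varepsilon.$$
The choices $h=1$ and $h=c/2$ give $\int c\,d\mu\ll\Delta$ and $\int c^2d\mu\ll\gamma$. In particular $\mathbf E\rho(\phi(P_1))\ll\Delta$.

Subtract the trivial function $\sum\phi(P_r)$. By (3.4) and its symmetric version, the bounds of Step 1 persist.

*Step 3: truncation.* For any two distinct terms $v,v'$ among the $2u+2$ terms of (3.2), we now have
$$\mathbf E\,\rho(v)\rho(v')\ll\gamma.\tag{3.5}$$
For two terms on the same side, use Proposition 2.3(1) and Step 1. For the two terms at the same $P_r$, use Proposition 2.3(2) and Step 2. In all other cases Proposition 2.3(2) gives the bound $\Delta^2+\varepsilon$ directly.

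Fix $c_0>0$ so small that coefficients of modulus at most $c_0$ force $|\Phi_f(g)|\le1$ and $|\Psi_g(f)|\le1$. By Step 1, larger coefficients occur with probability $\ll\gamma$.

Let $\Phi'(f,j)$ be the combination of the logarithms of $f_i$ at $g_j$ which has the coefficients of $\Phi_f$. If $|\Phi_f|>c_0$, put $\Phi'=0$ instead. Define $\Psi'(g,i)$ likewise, and put
$$Z_1=\sum[\alpha(f,P_r)]+\Phi',\qquad Z_2=\sum[\beta(g,P_r)]+\Psi'.$$
By (3.2), (3.3) and (3.5), $\|Z_1-Z_2\|^2\ll\gamma$ in $L^2(\mathbf E)$.

*Step 4: averaging.* Form $Z_1^\flat$ and $Z_2^\flat$ term by term, using the full means for $\Phi'$ and $\Psi'$. By Proposition 2.3(2), up to errors $\ll\varepsilon$,
$$\langle Z_1,Z_2\rangle=\langle Z_1^\flat,Z_2^\flat\rangle,\qquad\langle Z_k,Z_k^\flat\rangle=\|Z_k^\flat\|^2\quad(k=1,2).$$
Consequently
$$\|Z_1-Z_1^\flat\|^2+\|Z_2-Z_2^\flat\|^2+\|Z_1^\flat-Z_2^\flat\|^2\ll\gamma.$$

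Apply Lemma 3.2 to $Z_1^\flat-Z_2^\flat$ for each $(i,j)$. Fix $i_0$ and put $\phi_1=[\alpha]^\flat(i_0,\cdot)$. Then every $[\alpha]^\flat(i,\cdot)$ and every $[\beta]^\flat(j,\cdot)$ differs from $\phi_1$ by an affine function of $\ell$, up to an $L^2$-error $\ll\sqrt\gamma$.

Summed over the $P_r$, an affine function is constant up to $o(1)$. So $\Phi'^\flat$ plus a function of $i$ agrees with $\Psi'^\flat$ plus a function of $j$, up to $\ll\sqrt\gamma$. By Lemma 2.1(2), both are that close to a combination $T_\infty$ of $1$ and the $\lambda_\sigma$.

Hence the trivial function $T=\sum\phi_1(P_r)+T_\infty$ satisfies $\|Z_1-T\|^2\ll\gamma$. The coefficients of $T_\infty$ are $\ll\sqrt\Delta$, and $\phi_1^2\ll c$. By Step 2, the event $|T|>1/4$ has probability $\ll\gamma$.

*Step 5: removing the truncation.* Suppose that $|\Phi_f|\le c_0$ and $|T|\le1/4$. If all $|\alpha(f,P_r)|\le1$, then $Z=Z_1+O(\delta)$. If one of them exceeds $1$ and every other term on that side has modulus at most $1/(2u)$, then $|Z_1-T|\ge1/8$. The remaining case has probability $\ll\gamma$, by (3.5). Altogether $\mathbf E\rho(Z-T)\ll\gamma$, as required. ∎

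**Corollary 3.5.** *For every algebraic unit $\eta$ we have $\chi(x_0,\eta)=\chi(x_1,\eta)$.*

*Proof.* We may assume $\eta\in L$. Let $s>0$. By Proposition 3.4 and Lemma 3.3, we can subtract a trivial function and renormalize so that $|\Phi_f|\le s$ and $|\Psi_g|\le s$ for some $f$ and some $g$.

So the original coefficient at a zero of $f$ over $\sigma$ is $c_\sigma+O(s)$, plus a constant independent of the zero. The same holds for $g$, with the same $c_\sigma$. A unit has no finite valuations, and $\sum_\sigma\log|\sigma\eta|=0$. Hence the means of $\chi(\cdot,\eta)$ over the zeros of $f$ and over the zeros of $g$ both equal $\sum c_\sigma\log|\sigma\eta|+O(s)$.

By (3.1) with the constant function $\eta$, the map $\chi(\cdot,\eta)$ kills principal divisors. The two means are therefore $\chi(D_L,\eta)/\deg D_L$ and $\chi(x_0,\eta)$, where $D_L=e(x_1+m\deg t\cdot x_0)$. Now let $s\to0$. ∎

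### 3.3. From units to arbitrary elements

*Proof of Theorem 3.1.* We must show that $\chi(Q,\alpha)=0$ for every divisor class $Q$ of degree zero. Let $L$ be a large field of definition. Since its class group is finite, we may assume that $\alpha$ is a unit outside one place $v_0$.

Choose $\infty\in C(L)$. Choose disjoint reduced divisors $E,E_1$, made of points of $C(L)\setminus\{\infty\}$, whose degrees exceed twice the genus. Choose $h_0\in\mathcal O(C\setminus\infty)$ equal to $\alpha$ on $E$ and to $1$ on $E_1$. Around the points of $E+E_1$ take disjoint closed $v_0$-adic discs which avoid $\infty$ and the skeleton. We take them so small that $h_0$, divided by its value at the centre, is congruent to $1$ on each.

A suitable multiple $kQ$, with $k\ge1$, is as close to $0$ at $v_0$ as we like. In these degrees the Abel–Jacobi maps are projective bundles. So there are $L$-rational effective divisors $E'$ near $E$ and $E_1'$ near $E_1$ with
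$$E'-E\sim kQ,\qquad E_1'-E_1\sim-kQ.$$
Let $f$ have divisor $E'-E+E_1'-E_1$ and satisfy $f(\infty)=1$. It is a quotient of two nearby sections of one line bundle. Hence $|f|_{v_0}=1$ outside the discs. If $f$ is constant, then $kQ=0$ and we are done.

Let $\mathcal A$ be the integral closure of $\mathcal O_L[1/v_0][1/(f-1)]$ in $L(C)$. For sufficiently divisible $k'$ we construct $h\in\mathcal A$ such that:

- (a) at the zeros and poles of $f$, the function $h$ equals $\alpha^{k'}$ in the discs around $E$ and equals $1$ in the other discs;
- (b) $|h|=1$ on the skeleta at the places above $S$ other than $v_0$;
- (c) $h$ has no zeros in the discs.

The values in (a) are $k'$-th powers of fixed $v_0$-units. So they are congruent to $1$ modulo any prescribed ideal prime to $v_0$. Lifting them within a fixed finitely generated submodule of $\mathcal A$ gives (a) and (b).

Over $L_{v_0}$, the function $h_0^{k'}$ satisfies (c), and it satisfies (a) up to factors tending to $1$. Multiplying by an interpolating function close to $1$ gives (a) and (c). Strong approximation, in a finite-dimensional space of functions vanishing on the support of $\operatorname{div}f$, now gives all three conditions.

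The subschemes $f=0$ and $f=\infty$ of $\operatorname{Spec}\mathcal A$ are finite and flat over $\mathcal O_L[1/v_0]$. By (a), the function $h$ is a unit on them. So at every zero $z$ of $h$, the value $f(z)$ is a unit away from $v_0$. By (c) it is also a unit at $v_0$. At the poles of $h$ we have $f=1$.

Relation (3.1) applies to $(f,h)$. With Corollary 3.5 it gives
$$kk'\chi(Q,\alpha)=\sum_z\operatorname{ord}_z(h)\,\chi(z,f(z))=\chi\big(\infty,f(\operatorname{div}h)\big).$$
By Weil reciprocity, $f(\operatorname{div}h)=h(\operatorname{div}f)=1$. So the right side vanishes. ∎

## 4. Galois cohomology

We first translate Theorem 3.1 into $K$-theory. Part 1 of Theorem C then controls the locally trivial Galois classes, and part 2 controls the places of toric reduction.

### 4.1. Norm and boundary maps

*Proof of Theorem C.* A homomorphism $SK_1(C_{\overline F})\to\mathbb R$ is a symbol with $S=\varnothing$. By Theorem 3.1 it factors through the norm. Since $SK_1(C)_{\mathbb Q}$ injects into $SK_1(C_{\overline F})_{\mathbb Q}$, part 1 follows.

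For part 2, consider on the Berkovich curve at $v$ the piecewise constant one-form
$$\eta_v\{f,g\}=v(f)\,dv(g)-v(g)\,dv(f).$$
It satisfies the Steinberg relation. At a branch of a node of a regular semistable model it is, up to sign, the double residue. That is the order at the node of the tame symbol along the component.

By the slope formula, $\eta_v(\xi)$ satisfies Kirchhoff's law on any finite subgraph which contains $\Gamma_v$ and the paths to the relevant zeros and poles. On the ray to a point $z$ it equals $\pm v(\partial_z\xi)$. So for $\xi\in K_2(C)$ it is a cycle on $\Gamma_v$. This is the boundary map.

Suppose that the boundary map is not surjective. Then there are real cycles $\gamma_v$, not all zero, such that $r(\xi)=\sum_v\int_{\gamma_v}\eta_v(\xi)$ vanishes on $K_2(C)$. Extend $r$ to $K_2(\overline F(C))$ by averaging over Galois conjugates. Taking norms, we see that it vanishes on the kernel of the tame symbols. So
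$$r(\xi)=\sum_z\chi(z,\partial_z\xi)$$
for some $\chi$.

If $v(f)$ or $v(g)$ is constant on $\Gamma_v$, then $\eta_v\{f,g\}$ is exact there. Hence $\chi$ is a symbol. Theorem 3.1 and Weil reciprocity give $r=0$.

On the other hand, a ramified extension subdivides an edge on which some $\gamma_v$ is non-zero. Take two adjacent interior components of the resulting chain. Let $f,g$ be equations for them in the semilocal ring of all nodes and generic points of the fibres above $S$. Their valuations are overlapping tent functions on this edge, and they vanish on the other skeleta. So $r\{f,g\}\ne0$, a contradiction. ∎

### 4.2. Selmer groups

We use two published results.

- **Kato's Hasse principle** [K1, Theorem 0.8]. For a curve $C$ over a number field $F$, the map
$$H^3(F(C),\mathbb Z/p^k(2))\to\prod_vH^3(F_v(C),\mathbb Z/p^k(2))$$
is injective.
- **Finiteness** [Bl], [KS]. The group $CH_0$ of a regular proper flat surface over $\mathbb Z$ is finite. Hence so is that of every open subscheme.

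*Proof of Theorem A.* We first prove $H^1_f(F,V)=0$. This statement passes to direct summands and descends along finite extensions. So we may assume that $F$ is totally complex and that $V=H^1(C_{\overline F},\mathbb Q_p)$, where $C$ has a rational point and split semistable reduction. Enlarge $S$ so that $C$ has a smooth proper model $\mathcal C$ over $U=\operatorname{Spec}\mathcal O_{F,S}$. Put $T=H^1(C_{\overline F},\mathbb Z_p)$.

*Locally trivial classes.* The section splits the Leray spectral sequence, compatibly with base change:
$$H^3(\mathcal C,\mathbb Z_p(2))=H^2(G_{F,S},T(2))\oplus H^1(U,\mathbb Z_p(1)).$$
The second summand is the image of the Gysin map of the section.

Let $c$ belong to the first summand and be trivial at every $v\in S$. It is trivial at the other finite places too, since finite fields have cohomological dimension one. By Kato's theorem, each reduction $c_k$ modulo $p^k$ vanishes at the generic point of $\mathcal C$.

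By purity, $c_k$ is then the class of an element $\phi\in\bigoplus_Yk(Y)^\times$, where $Y$ runs through the integral curves on $\mathcal C$, with $\operatorname{div}\phi=p^kz$ for a zero-cycle $z$. Put $h=\#CH_0(\mathcal C)$ and write $hz=\operatorname{div}\phi'$. Then $hc_k$ is the class of $h\phi-p^k\phi'$, which lies in $\mathcal Z=\ker(\operatorname{div})$.

The class maps on $\mathcal Z$ are compatible as $k$ varies, and they kill tame symbols. As $H^3(\mathcal C,\mathbb Z_p(2))$ is finitely generated, $hc$ lies in the $\mathbb Z_p$-span of the classes of $\mathcal Z$.

The norm of an element of $\mathcal Z$ is an $S$-unit. Subtract this unit, placed on the section. By Theorem C(1), a multiple of the difference is a tame symbol plus a vertical element of $\mathcal Z$. A vertical element consists of constants on smooth fibres, so it is torsion.

Thus the classes of $\mathcal Z$ lie rationally in the second summand, and $c$ is torsion. By Poitou–Tate duality,
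$$\ker\Big(H^1(G_{F,S},V)\to\bigoplus_{v\in S}H^1(F_v,V)\Big)=0.\tag{4.1}$$

*Local components.* For $v\in S$, the trivial representation $H^1(\Gamma_v,\mathbb Q_p)$ is contained in $V$. The quotient has Frobenius weights $1$ and $2$, read on $D_{\rm st}$ if $v\mid p$. Also $\mathrm{Fil}^0D_{\rm dR}(V)=D_{\rm dR}(V)$. Let $\kappa_v\in H^1(F_v,\mathbb Z_p)$ be the unramified generator. It follows that
$$H^0(F_v,V)=H^1(\Gamma_v,\mathbb Q_p),\qquad H^1_f(F_v,V)=H^0(F_v,V)\cup\kappa_v.$$

For $\xi\in K_2(C)$, let $\mathrm{reg}(\xi)\in H^1(F,V(2))$ be its étale class. We have
$$\kappa_v\cup\mathrm{reg}(\xi)\in H^2(F_v,V(2))\subset H^3(C_{F_v},\mathbb Q_p(2)).$$
At a branch of a node, the invariant of the corresponding two-dimensional local field sends $\kappa_v\cup\{f,g\}$ to the double residue of $\{f,g\}$, up to sign [K1]. So the boundary map factors linearly through
$$K_2(C)\otimes\mathbb Q_p\to\bigoplus_{v\in S}H^2(F_v,V(2)),\qquad\xi\mapsto(\kappa_v\cup\mathrm{reg}\,\xi)_v.\tag{4.2}$$
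Since $V(2)^*(1)\cong V$, local duality gives $\dim H^2(F_v,V(2))=\dim H_1(\Gamma_v,\mathbb Q)$. By Theorem C(2), the map (4.2) is surjective.

Now let $c\in H^1_f(F,V)$. For $v\notin S$ we have $c_v=0$, by weights. For $v\in S$ write $c_v=\gamma_v\cup\kappa_v$. Global reciprocity gives
$$\sum_{v\in S}\langle\gamma_v,\kappa_v\cup\mathrm{reg}\,\xi\rangle=0\qquad\text{for all }\xi\in K_2(C).$$
By the surjectivity of (4.2), every $\gamma_v$ vanishes. By (4.1), $c=0$.

*The remaining assertions.* We return to the original $A$, $F$ and $S$. By Poitou–Tate duality, the kernel of the localization map in Theorem A is dual to a subspace of $H^1_f(F,V)=0$. Its cokernel is dual to $H^0(F,V)=0$.

Finally, the Euler characteristic formula of Fontaine and Perrin-Riou [FP, II.2.2] gives
$$\dim H^1_f(F,V(2))-\dim H^1_f(F,V)=\sum_{v\mid p}\dim_{\mathbb Q_p}\frac{D_{{\rm dR},v}(V(2))}{\mathrm{Fil}^0}-\sum_{v\mid\infty}\dim H^0(F_v,V(2)).$$
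The right side equals $2[F:\mathbb Q]\dim A-[F:\mathbb Q]\dim A$. ∎

**Remark 4.1.** For $v\mid p$, the Bloch–Kato exponential identifies $H^1_f(F_v,V(2))$ with $H^1_{\rm dR}(A/F_v)$. Through this identification one reads syntomic regulators [NN], [EY]. By Theorem A, localization maps a space of dimension exactly $[F:\mathbb Q]\dim A$ to $H^1_{\rm dR}(A/F)\otimes_{\mathbb Q}\mathbb Q_p$, which has twice that dimension. This is the shape required for Perrin-Riou's regulator, with no hypothesis on the reduction of $A$.

### 4.3. The weak Leopoldt conjecture

*Proof of Theorem B.* We may assume $\mu_{2p}\subset F$. Then $F_\infty/F$ is a $\mathbb Z_p$-extension, with layers $F_k$. Let $T\subset V$ be a stable lattice, and put
$$\mathbf H^2=\varprojlim_kH^2(G_{F_k,S},T(2)).$$
This is a finitely generated module over the Iwasawa algebra. Its coinvariants at level $k$ are $H^2(G_{F_k,S},T(2))$.

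By Theorem A over $F_k$ and local duality, these coinvariants have rank at most $2\dim A$ times the number of places of $F_k$ above $S$. That number is bounded, because no finite place splits completely in $F_\infty$. Hence $\mathbf H^2$ is a torsion module, and so are all its Tate twists.

Since $V_pA\cong V(1)$, this is equivalent to $H^2(G_{F_\infty,S},A[p^\infty])=0$ [PR, Proposition 1.3.2]. A non-zero characteristic power series has only finitely many zeros. Therefore $H^2(G_{F,S},V(r))=0$ for all but finitely many $r$. ∎
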